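\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Div}{Div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Random walks on groups and the divergence threshold for the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-degenerate central limit theorem for random walks with finite second moment on every finitely generated group that is not virtually cyclic and whose divergence grows faster than $r^2/\log r$. No group action and no distinguished geodesic is assumed. The threshold is sharp: we construct a group with a Morse element and divergence at least $cr^2/\log r$ on which a simple random walk has no Gaussian limit under any normalization.
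\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word metric $d$, and write $|g|=d(id,g)$. A probability measure $\mu$ on $G$ defines the random walk
\[
Z_n=g_1\cdots g_n,
\]
where the $g_i$ are independent with law $\mu$. We call $\mu$ \emph{admissible} if its support generates $G$ as a semigroup. A basic problem, going back to the work of Furstenberg and Kesten on matrix products \cite{FK}, is to decide which limit laws for sums of real random variables survive in this setting. The law of large numbers for $|Z_n|$ always does. The central limit theorem (CLT) already fails on $F_2\times\Z$, and the known positive results mostly rely on some form of negative curvature.

Benoist and Quint \cite{BQ} proved the CLT on hyperbolic groups under a finite second moment. Mathieu and Sisto \cite{MS} proved it for word metrics on acylindrically hyperbolic groups under a finite exponential moment, and Choi \cite{Choi1} proved it in the presence of strongly contracting elements under a finite second moment. The hypotheses of the last two results are not known to pass through quasi-isometries. This led Goldsborough and Sisto \cite{GS} to introduce superlinear-divergent elements. Chawla, Choi, He and Rafi \cite{CCHR} then obtained a CLT under a purely quasi-isometry invariant hypothesis: $G$ has exponential growth and contains a superlinear-divergent quasi-geodesic. Their theorem requires a finite $p$-th moment for some $p>2$ and does not assert that the drift or the variance is positive.

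We show that the classical divergence of the group is enough, and we find exactly how much of it is needed. Let $B(r)=\{g:|g|<r\}$. For an integer $r\ge1$ put
\[
\Div(r)=\max_{|a|=|b|=2r}\ \inf\{\text{length of }p:\ p\text{ is a path from $a$ to $b$ avoiding }B(r)\},
\]
where $\inf\emptyset=\infty$. Up to linear rescaling and linear error, this function is a quasi-isometry invariant \cite{Ger,DMS}.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group that is not virtually cyclic, and suppose that
\begin{equation}\label{eq:div}
\lim_{r\to\infty}\frac{\Div(r)}{r^2/\log r}=\infty.
\end{equation}
Let $\mu$ be an admissible measure on $G$ with finite second moment. Then there exist $\lambda,\sigma>0$ such that
\[
\frac{|Z_n|-\lambda n}{\sigma\sqrt n}\to\mathcal N(0,1)\quad\text{in distribution}.
\]
\end{theorem}

There is no growth assumption, and the moment assumption cannot be weakened even for free groups \cite{Choi2}. Theorem \ref{thm:main} contains the CLT of \cite{CCHR}, by the following observation (see Appendix \ref{app:super} for the definition and the proof).

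\begin{prop}\label{prop:super}
If $G$ contains an $(f,\theta)$--divergent bi-infinite quasi-geodesic, then there are $c,c'>0$ such that $\Div(r)\ge c'rf(cr)$ for all large $r$.
\end{prop}

So the superlinearity of $f$ required in \cite{CCHR} can be relaxed to $f(r)\log r/r\to\infty$. Theorem \ref{thm:main} also applies to groups of quadratic divergence, which contain no superlinear-divergent quasi-geodesic. In particular it applies to every group, other than a virtually cyclic one, that is quasi-isometric to a group with a contracting quasi-geodesic in its Cayley graph \cite[Lemma 6.7]{BD}. We do not know whether all acylindrically hyperbolic groups satisfy \eqref{eq:div}, so we do not claim to recover \cite{MS}.

One might hope to replace \eqref{eq:div} by the existence of a Morse geodesic, which is perhaps the most natural quasi-isometry invariant form of negative curvature. This is impossible, and the rate in \eqref{eq:div} cannot be lowered at all.

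\begin{theorem}\label{thm:sharp}
There is a group $\Gamma$ with a finite symmetric generating set such that:
\begin{enumerate}
\item $\Gamma$ surjects onto $F_2$ and contains a Morse element;
\item $\Div(r)\ge cr^2/\log r$ for some $c>0$ and all large $r$;
\item for the simple random walk on $\Gamma$, there are no sequences $c_n\in\mathbb R$ and $s_n>0$ such that $(|Z_n|-c_n)/s_n\to\mathcal N(0,1)$ in distribution.
\end{enumerate}
\end{theorem}

\subsection*{Outline of the paper}
The proof in \cite{CCHR} applies Gou\"ezel's pivoting technique to segments of length $\epsilon\log n$ of a fixed geodesic. We keep the observation that a walk of length $n$ sees every word of length $\epsilon\log n$, but use it differently. Suppose that the walk lands, with a probability that is not too small, in a set whose points are joined by short paths around the ball $B(r)$. We chain $O(r/\log r)$ translates of this set into a detour of length $O(r^2/\log r)$, which contradicts \eqref{eq:div}. This is carried out in Section \ref{sec:link}, using the exponential growth established in Section \ref{sec:div}. In Section \ref{sec:prob} we deduce positive drift, then a deviation inequality in the spirit of \cite{MS}, and then the CLT. Theorem \ref{thm:sharp} is proved in Appendix \ref{app:sharp}, independently of the other sections.

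\section{Divergence}\label{sec:div}

Paths are edge paths in the Cayley graph, $[x,y]$ is a geodesic from $x$ to $y$, and $B(x,r)=xB(r)$. We write $V(r)=\#B(r)$ and
\[
(x,y)_z=\tfrac12\big(d(x,z)+d(y,z)-d(x,y)\big).
\]
Recall that $(x,y)_z\le d(z,[x,y])$.

\begin{lem}\label{lem:balls}
Let $G$ be infinite and let $r\ge1$ be an integer. There are balls $D_1,D_2\subset B(9r)\setminus B(r)$ of radius $4r$ such that every path from $D_1$ to $D_2$ avoiding $B(r)$ has length at least $\Div(r)-22r$.
\end{lem}

\begin{proof}
Let $a,b$ realize $\Div(r)$, and take a bi-infinite geodesic through $a$. Its two rays from $a$ cannot both meet $B(r)$, since points of $B(r)$ are less than $2r$ apart and more than $r$ from $a$. Following a ray that avoids $B(r)$ for at most $7r$ steps, we reach a point $a'$ with $|a'|=5r$. Put $D_1=B(a',4r)$. Every point of $D_1$ is joined to $a$ outside $B(r)$ by a path of length at most $11r$. Define $D_2$ from $b$ in the same way.
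\end{proof}

\begin{lem}\label{lem:growth}
If $G$ is not virtually cyclic and $\Div(r)\ge r^{3/2}$ for all large $r$, then $G$ has exponential growth.
\end{lem}

\begin{proof}
A group that satisfies a law and is not virtually cyclic has linear divergence \cite{DS,DMS}, so $G$ is not virtually nilpotent. By \cite[Corollary 11.2]{BGT}, a group with $\liminf V(2r)/V(r)<\infty$ is virtually nilpotent. Hence $V(2r)/V(r)\to\infty$.

Let $n$ be large and $r=r(n)=\lceil(20n)^{2/3}\rceil$, so that $\Div(r)\ge20n$. Take $D_1,D_2$ from Lemma \ref{lem:balls}, and fix a geodesic $[id,x]$ for each $x\in B(n)$. If $u\in D_i$ and $u[id,x]$ meets $B(r)$, it does so within $10r$ steps. Then $u$ maps into $B(2r)$ one of the at most ten vertices of $[id,x]$ with length in $\{0,r,\dots,9r\}$. For a given $x$, this happens for at most $10V(2r)\le V(4r)/2$ elements $u$. By averaging, there is $u_i\in D_i$ such that
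\[
U_i=\{u_ix:\ x\in B(n),\ u_i[id,x]\cap B(r)=\emptyset\}
\]
has at least $V(n)/2$ elements.

By Lemma \ref{lem:balls}, every geodesic from $U_1$ to $U_2$ meets $B(r)$. So if $(z_1,z_2)\in U_1\times U_2$ and $g=z_1^{-1}z_2$, then $z_1\in B(r)y^{-1}$ for a vertex $y$ of a fixed geodesic $[id,g]$. Thus each $g\in B(2n+18r)$ arises from at most $3nV(r)$ pairs, and
\[
V(2n+18r)\ge\frac{V(n)^2}{12nV(r)}\ge\frac{V(n)^2}{V(n^{3/4})},
\]
where we used $V(2s)/V(s)\to\infty$ again.

Define $n_{k+1}=2n_k+18r(n_k)$, starting from a large $n_0$. Then $n_k\asymp2^k$, and $v_k=\log V(n_k)$ satisfies
\begin{equation}\label{eq:rec}
v_{k+1}\ge2v_k-v_{\lfloor4k/5\rfloor}
\end{equation}
for large $k$. The increments $d_k=v_{k+1}-v_k>0$ therefore eventually satisfy $d_k\ge d_{k-1}+d_{k-2}$. It follows that $v_j=O(d_j)$ and $d_j=O(2^{-(k-j)/2}d_{k-1})$ for $j<k$. Hence $v_{\lfloor4k/5\rfloor}=O(2^{-k/10}v_k)$. Substituting this in \eqref{eq:rec} gives $v_k\ge c2^k$ for some $c>0$.
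\end{proof}

\subsection{Convention}
In Sections \ref{sec:link} and \ref{sec:prob}, $G$ and $\mu$ are as in Theorem \ref{thm:main}. By Lemma \ref{lem:growth} and submultiplicativity, $V(r)=e^{vr+o(r)}$ with $v>0$. We use a two-sided sequence of increments $(g_i)_{i\in\Z}$, with $Z_0=id$, $Z_i=Z_{i-1}g_i$ and $\F_j=\sigma(g_i:i\le j)$. \emph{Until Section \ref{sec:clt} we also assume that $\mu(id)\ge1/2$.}

For any measure with $\mu^{*k}(id)>0$, the measure $\mu^{*kn}$ is a binomial mixture of the powers of a fixed measure. Comparing binomial distributions gives
\begin{equation}\label{eq:tv}
\|\mu^{*k(n+1)}-\mu^{*kn}\|_1=O(n^{-1/2}).
\end{equation}

\section{Linkage}\label{sec:link}

Given a non-empty set $A\subset G$, write $g\sim g'$ if $g^{-1}A\cap g'^{-1}A\ne\emptyset$. This relation is reflexive, symmetric and invariant under right translation. The next lemma is a covering statement for sets that the walk is likely to hit. Its proof is in the spirit of Ruzsa's covering lemma and of the pigeonhole argument of Sanders \cite{San}.

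\begin{lem}\label{lem:cover}
There is $c>0$ such that the following holds for all large $r$. Let $T\ge\sqrt r$ and $\mu^{*T}(A)>r^{-1/20}$. Then there is a non-empty set $Q$ of at most $2r^{1/20}$ elements, all of length at most $r$, with this property: for each $q\in Q$ and each $w$ with $|w|\le L:=\lfloor c\log r\rfloor$, there are $q'\in Q$ and $g$ with $|g|\le r$ such that
\[
qw^{-1}\sim g\sim q'.
\]
\end{lem}

\begin{proof}
Choose $k_0$ and $p\in(0,1)$ such that $\mu^{*k_0}(s)\ge p$ whenever $|s|\le1$, and choose $c$ so that $p^{-L}\le r^{1/20}$. With $m=k_0L$ we have $\mu^{*m}(w)\ge r^{-1/20}$ for $|w|\le L$. Put
\[
\alpha=r^{-1/20},\quad N=\lceil2/\alpha\rceil,\quad\eta=\frac{\alpha}{2N},\quad\theta_k=\alpha-k\eta\ \ (0\le k\le N),\quad\Lambda=\lfloor\sqrt r\rfloor,
\]
and let $f(g)=\mu^{*T}(g^{-1}A)$. Call a finite set $F\subset G$ a \emph{packing} if no two distinct elements of $F$ are related by $\sim$. Then $\sum_{g\in F}f(g)\le1$, and every right translate of $F$ is a packing. Let
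\[
\Phi(\rho,k)=\max_F\sum_{g\in F}(f(g)-\theta_k)_+,
\]
the maximum being over packings whose elements have length at most $\rho$.

The sum $\sum_k\Phi(\rho,k)$ lies in $[0,N+1]$, and each term is non-decreasing in $\rho$. So there is $\rho\in\{0,\Lambda,\dots,(\Lambda-1)\Lambda\}$ with
\begin{equation}\label{eq:flat}
\Phi(\rho+\Lambda,k)-\Phi(\rho,k)\le(N+1)/\Lambda\quad\text{for all }k.
\end{equation}
Let $P_k=\{g:|g|\le\rho,\ f(g)>\theta_k\}$. These sets increase with $k$ and contain $id$. The largest size of a packing in $P_k$ lies between $1$ and $2/\alpha$, so it is the same for some consecutive indices $k$ and $k+1$. Let $Q$ be a largest packing in $P_k$. Then every element of $P_{k+1}$ is related to an element of $Q$.

Let $F\subset P_{k+1}$ be a packing that attains $\Phi(\rho,k+1)$, and put
\[
\phi(w)=\sum_{g\in F}(f(gw)-\theta_{k+1})_+,\qquad\Phi^+=\Phi(\rho+\Lambda,k+1).
\]
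Then $\phi\le1$, and $\phi(w)\le\Phi^+$ when $|w|\le\Lambda$. Since $\E f(gZ_m)=\mu^{*(T+m)}(g^{-1}A)$ and the sets $g^{-1}A$, $g\in F$, are disjoint, \eqref{eq:tv} gives
\[
\E\phi(Z_m)\ge\mu^{*(T+m)}\Big(\bigcup_{g\in F}g^{-1}A\Big)-\theta_{k+1}\#F\ge\Phi(\rho,k+1)-O(m/\sqrt T).
\]
Together with \eqref{eq:flat} and $\Prob(|Z_m|>\Lambda)=O(m/\Lambda)$, this yields
\[
\sum_{|w|\le\Lambda}\mu^{*m}(w)\big(\Phi^+-\phi(w)\big)=O(r^{-1/4}\log r).
\]
All the terms are non-negative and $\eta\asymp r^{-1/10}$. So for \emph{every} $w$ with $|w|\le L$,
\[
\Phi^+-\phi(w)=O(r^{-1/5}\log r)<\eta.
\]

Now let $q\in Q$. If $q$ were related to no element of $Fw$, the packing $Fw\cup\{q\}$ would show that $\Phi^+\ge\phi(w)+\eta$. Hence $q\sim gw$, that is, $qw^{-1}\sim g$, for some $g\in F$. Finally, $g\in P_{k+1}$ is related to some $q'\in Q$.
\end{proof}

\begin{definition}
Points $x$ and $y$ are \emph{$(K,r)$--linked around $z$} if they are joined by a path of length at most $Kr$ whose vertices all satisfy $r\le d(z,\cdot)\le Kr$.
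\end{definition}

\begin{prop}\label{prop:link}
For each $K\ge1$ there is $r_0$ such that, for all $r\ge r_0$, $T\ge\sqrt r$ and $x\in G$,
\[
\Prob\big(x\text{ and }Z_T\text{ are $(K,r)$--linked around }id\big)\le r^{-1/25}.
\]
\end{prop}

\begin{proof}
Let $A$ be the set of points linked to $x$, and suppose that $\mu^{*T}(A)>r^{-1/25}$ with $r$ large. Note that $x\in A$ and $|x|\le Kr$. Put $s=\lfloor r/11\rfloor$, and apply Lemmas \ref{lem:balls} and \ref{lem:cover} with $s$ in place of $r$ to obtain $D_1,D_2,Q$ and $L$. If $|h|<10s$, then any two points of $hA$ are joined by a path of length at most $2Kr$ avoiding $B(s)$.

Fix a geodesic $[id,q^{-1}x]$ for each $q\in Q$. The number of $u\in G$ that translate one of these geodesics so that it meets $B(s)$ is at most $\#Q\cdot(Kr+s+1)V(s)$. By exponential growth this is less than $V(4s)$. So there are $u_1\in D_1$ and $u_2\in D_2$ such that all the paths $u_i[id,q^{-1}x]$ avoid $B(s)$.

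Choose points $u_1=z_0,z_1,\dots,z_m=u_2$ on $[u_1,id]\cup[id,u_2]$ with consecutive distances at most $L$ and $m\le18s/L+1$. Start from any $q_0\in Q$. Given $q_j$, apply Lemma \ref{lem:cover} to $w=z_{j+1}^{-1}z_j$ to get $q_jw^{-1}\sim h_j\sim q_{j+1}$ with $|h_j|\le s$ and $q_{j+1}\in Q$. Then each of the sets
\[
z_jq_j^{-1}A=z_{j+1}(q_jw^{-1})^{-1}A,\qquad z_{j+1}h_j^{-1}A,\qquad z_{j+1}q_{j+1}^{-1}A
\]
meets the next one. We obtain a chain of $2m+1$ sets of the form $hA$ with $|h|<10s$. The first contains $u_1q_0^{-1}x$ and the last contains $u_2q_m^{-1}x$. Hence $u_1$ and $u_2$ are joined outside $B(s)$ by a path of length at most $2(Kr+s)+2Kr(2m+1)$. By Lemma \ref{lem:balls}, $\Div(s)\le C(K)s^2/\log s$. This contradicts \eqref{eq:div} for large $r$.
\end{proof}

\section{Probabilistic part}\label{sec:prob}

Since the increments are independent, Proposition \ref{prop:link} gives
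\begin{equation}\label{eq:link}
\Prob\big(Z_i\text{ and }Z_k\text{ are $(K,r)$--linked around }Z_j\,\big|\,\F_j\big)\le r^{-1/25}
\end{equation}
whenever $i<j$, $k-j\ge\sqrt r$ and $r\ge r_0(K)$. We write
\[
\Sigma(i,k)=\sum_{i<j\le k}|g_j|,\quad m_1=\E|g_1|,\quad C_0=m_1+2,\quad a_n=\E|Z_n|,\quad\lambda=\lim\frac{a_n}n=\inf\frac{a_n}n.
\]
A \emph{dyadic} number is a number $2^k$ with $k\ge0$ an integer.

\subsection{Positive drift}

\begin{lem}\label{lem:mean}
With $\kappa=1/400$, we have $a_n=\lambda n+O(n^{1-\kappa})$ for dyadic $n$.
\end{lem}

\begin{proof}
Write $n=MT$ with $M,T$ dyadic and $M\asymp n^{1/100}$, and put $y_j=Z_{jT}$ for $|j|\le M$. By Chebyshev's inequality and \eqref{eq:link}, the following hold outside an event of probability $O(M/T+M^3T^{-1/25})=O(n^{-2\kappa})$. Consecutive points $y_j$ are at most $C_0T$ apart, and there are no $i<j<k$ and dyadic $r\in[T,2C_0n]$ such that $y_i,y_k$ are $(20,r)$--linked around $y_j$.

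Assume this, and let $\gamma=[y_{-M},y_M]$. As in the proof of the Morse lemma, choose $j$ maximizing $D=d(y_j,\gamma)$, and suppose that $D\ge C_0T$. Let $k$ be the first index after $j$ with $d(y_k,y_j)\ge2D$, or $k=M$ if there is none. Define $i<j$ symmetrically. Both $y_i$ and $y_k$ are within $3D$ of $y_j$. Go from $y_i$ to $\gamma$ by a shortest path, then along $\gamma$, then to $y_k$ by a shortest path. The resulting path has length at most $10D$, avoids $B(y_j,D)$ and stays within $8D$ of $y_j$. This is a forbidden link, with $r$ the dyadic number in $(D/2,D]$. Hence $(Z_{-n},Z_n)_{id}\le D<C_0T$.

On the exceptional event we use $(Z_{-n},Z_n)_{id}\le|Z_n|$ and the Cauchy--Schwarz inequality. We obtain $2a_n-a_{2n}=2\E(Z_{-n},Z_n)_{id}=O(n^{1-\kappa})$. Divide by $2n$ and sum over $n,2n,4n,\dots$.
\end{proof}

\begin{prop}\label{prop:drift}
We have $\lambda>0$, and $\Prob(|Z_n|<\lambda n/2)=O(n^{-\kappa/2})$ for dyadic $n$.
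\end{prop}

\begin{proof}
Fix $J=2^b>2^{1/\kappa}$, and then $\epsilon\in(0,1)$ with $(1-\epsilon)^b(J-1)-1\ge J/2$. Let $W=|Z_{-n}|+|Z_n|$ and let $s$ be large. Suppose that $d(Z_{-n},Z_n)<(1-\epsilon)W-s$. Then $W>s$, and $[Z_{-n},Z_n]$ is a $(4/\epsilon,r)$--link around $id$ for the dyadic $r\in(\epsilon W/4,\epsilon W/2]$. Now $\Prob(W>n^2)=O(1/n)$. Summing \eqref{eq:link} over dyadic $r\in(\epsilon s/4,n^2]$, we find that
\[
d(Z_{-n},Z_n)\ge(1-\epsilon)(|Z_{-n}|+|Z_n|)-s
\]
outside an event of probability $O(s^{-1/25}+n^{-1})$. Apply this to the $J-1$ bisections that cut $[0,Jn]$ into $J$ blocks. Outside an event whose probability is of the same order,
\begin{equation}\label{eq:blocks}
|Z_{Jn}|\ge(1-\epsilon)^b\sum_{j=1}^Jd(Z_{(j-1)n},Z_{jn})-Js.
\end{equation}

Put $q=1/(2J^2)$, and suppose that $\Prob(|Z_n|<t)\le q$, where $t$ and $n$ are large. The probability that two or more blocks in \eqref{eq:blocks} have length less than $t$ is at most $J^2q^2/2=q/4$. Taking $s=t/J$, we conclude that $\Prob(|Z_{Jn}|<Jt/2)\le q$. We can start this induction with any large $t$ and a sufficiently large dyadic $n$, because $G$ is infinite and so $\mu^{*n}\to0$ pointwise. Thus $a_{J^kn}\ge(1-q)t(J/2)^k$ for all $k$. Since $J/2>J^{1-\kappa}$, Lemma \ref{lem:mean} forces $\lambda>0$.

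For the tail estimate, cut $[0,n]$ into blocks of dyadic length $l\asymp\sqrt n$, and let $W'$ be the sum of the displacements of the walk over the blocks. Then $\E W'\ge\lambda n$ and $\operatorname{Var}W'=O(nl)$. Moreover $W'-|Z_n|$ is non-negative, with mean $O(nl^{-\kappa})$ by Lemma \ref{lem:mean}. The inequalities of Chebyshev and Markov finish the proof.
\end{proof}

\subsection{Deviation inequality}

Define
\[
\Delta=\sup_{a\le0\le c}(Z_a,Z_c)_{id}.
\]
The CLT of \cite{MS} needs second moments of Gromov products. We will use the following weighted first moment instead.

\begin{prop}\label{prop:dev}
We have $\E[(1+|g_0|)\Delta]<\infty$.
\end{prop}

\begin{proof}
Let $M$ be a large even integer, to be chosen in Step 3, and put $K=140MC_0/\lambda$. For dyadic $T$, let $r=\lambda T/20$ and $y_j=Z_{jT}$ for $|j|\le M$. Call an index $j\in[-M,M-1]$ \emph{bad} if $d(y_j,y_{j+1})<10r$, or if $y_{j+1}$ is $(K,r)$--linked around $y_j$ to some $y_i$ with $-M\le i<j$. Otherwise call it \emph{good}. Let $b=8/\kappa$. We say that the scale $T$ is \emph{regular} if $T>1$, fewer than $b$ indices are bad, and $\Sigma(jT,(j+1)T)\le C_0T$ for $-M\le j<M$.

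\medskip
\textbf{Step 1.} We show that
\begin{equation}\label{eq:irregular}
\sum_{T\text{ dyadic}}T\,\E\big[(1+|g_0|)\,1_{\{T\text{ is not regular}\}}\big]<\infty.
\end{equation}
The event that $j$ is bad belongs to $\F_{(j+1)T}$. By \eqref{eq:link} and Proposition \ref{prop:drift}, its probability given $\F_{jT}$ is $O(T^{-\kappa/2})$. So at least $b$ indices are bad with probability $O(T^{-4})$, and by Cauchy--Schwarz these events contribute a finite amount to \eqref{eq:irregular}.

If a block has $\Sigma>C_0T$, then either $|g_0|>T$, or the lengths of the increments of the block other than $g_0$ add up to more than $(m_1+1)T$. The first case contributes $\sum_TT\E[(1+|g_0|)1_{\{|g_0|>T\}}]$, which is finite by the second moment assumption. The second case is independent of $g_0$. Truncating the increments at $T$ and taking fourth moments gives
\[
\Prob\big(\Sigma(0,T)>(m_1+1)T\big)\le T\Prob(|g_1|>T)+O\big(T^{-3}\E[|g_1|^41_{\{|g_1|\le T\}}]+T^{-2}\big).
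\]
After multiplication by $T$ this is summable over dyadic $T$, again by the second moment assumption.

\medskip
\textbf{Step 2.} Let $T$ be regular. We find constants $C_1,C_2$, independent of $M$ and $T$, such that for $-M\le i\le k\le M$:
\begin{enumerate}[label=(\alph*)]
\item $d(y_i,y_k)\ge2r(k-i-C_1-2)$;
\item every path from $y_i$ to $y_k$ of length at most $3MC_0T$ passes within $C_2T$ of every $Z_t$ with $iT\le t\le kT$.
\end{enumerate}

First, if $j$ is good, then $d(y_i,y_{j+1})\ge4r$ for all $i\le j$. Otherwise $i<j$ and $[y_i,y_{j+1}]$ would be a link around $y_j$.

Next, fix geodesics $[y_l,y_{l+1}]$. If $l-1$ and $l$ are good, then $[y_l,y_{l+1}]$ avoids $B(y_j,r)$ for all $j<l$. Indeed, suppose that it contains a point $z$ of this ball. Since $d(y_j,y_l)\ge4r$, the path $[y_j,z]\cup[z,y_{l+1}]$ stays at distance more than $3r$ from $y_l$. It links $y_j$ to $y_{l+1}$ around $y_l$, a contradiction.

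Call $j\in(-M,M)$ \emph{clean} if $j-1$ and $j$ are good and $B(y_j,r)$ misses $[y_l,y_{l+1}]$ for all $l>j$. The points $y_j$ with $j-1$ good are pairwise at least $4r$ apart. So a geodesic of length at most $C_0T$ meets at most $1+10C_0/\lambda$ of the corresponding balls. By the previous paragraph, only $2b$ values of $l$ matter. Hence at most $C_1=\lceil2b(2+10C_0/\lambda)\rceil$ indices in $(-M,M)$ are not clean.

Let $j$ be clean with $i<j<k$, and let $p$ be a path as in (b). Then $p$ meets $B(y_j,r)$. Otherwise we could continue $p$ from $y_k$ back to $y_{j+1}$ along the chosen geodesics, and obtain a $(K,r)$--link from $y_i$ to $y_{j+1}$ around $y_j$. This proves (b) with $C_2=(C_1+2)C_0$. Taking $p=[y_i,y_k]$ proves (a).

\medskip
\textbf{Step 3.} Put $C_3=C_2+C_0$, and choose $M$ so large that
\[
MC_0\ge8C_3\quad\text{and}\quad\frac\lambda{10}\Big(\frac M2-C_1-2\Big)-C_0>C_2+2C_3.
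\]
Fix $a\le0\le c$ and $\gamma=[Z_a,Z_c]$. Let $H(T)$ be the statement that $d(Z_t,\gamma)\le C_3T$ for all $t\in[a,c]$ with $|t|\le MT/2$. It is trivially true for large $T$. We claim that $H(2T)$ implies $H(T)$ when $T$ is regular.

Let $i$ and $k$ be the least and greatest indices in $[-M,M]$ with $iT,kT\in[a,c]$, and let $t$ be as in $H(T)$. If $t\notin[iT,kT]$, then $Z_t$ is within $C_0T$ of an endpoint of $\gamma$. Otherwise let $p$ go from $y_i$ to $\gamma$ by a shortest path, then along $\gamma$, then to $y_k$ by a shortest path. By $H(2T)$ the two connecting paths have length at most $2C_3T$. So $p$ has length at most $3MC_0T$, and by (b) it passes within $C_2T$ of $Z_t$.

If $i>-M$, the connecting path at $y_i$ has length at most $d(y_i,Z_a)\le C_0T$. If $i=-M$, then (a) gives $d(Z_t,y_i)>(C_2+2C_3)T$, so this connecting path does not come within $C_2T$ of $Z_t$. The same holds at $y_k$. In all cases $d(Z_t,\gamma)\le C_3T$, which proves the claim.

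By \eqref{eq:irregular}, there is almost surely a largest scale $T^*$ that is not regular. Then $H(2T^*)$ holds for all $a$ and $c$. So $\Delta\le2C_3T^*$, and \eqref{eq:irregular} completes the proof.
\end{proof}

\subsection{Central limit theorem}\label{sec:clt}

We now drop the assumption $\mu(id)\ge1/2$. The walk driven by $\frac12(\delta_{id}+\mu)$ is obtained from the $\mu$--walk by inserting idle steps according to independent fair coins. This halves $\lambda$ and leaves $\Delta$ unchanged. Also, with probability $1/2$ and independently of the $\mu$--walk, its increment at time $0$ is $g_0$. Therefore $\lambda>0$ and Proposition \ref{prop:dev} hold for $\mu$ itself.

The proof below uses Gordin's martingale approximation \cite{Gor}. Constructing the approximation in $L^1$ and checking square integrability afterwards is also an idea of Gordin; see \cite{EJ}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
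Let $\tau$ be the shift, so that $g_i\circ\tau=g_{i+1}$. For $j,n\ge0$ put
\[
\beta_j=d(Z_{-j},Z_1)-|Z_{-j}|,\qquad\psi_{j,n}=2\E[(Z_{-j},Z_n)_{id}\mid\F_0].
\]
Then $|\beta_j|\le|g_1|$ and $0\le\psi_{j,n}\le2\E[\Delta\mid\F_0]$. For $n\ge1$, the definition of the Gromov product gives
\[
\E[d(Z_{-j},Z_n)\mid\F_1]-\E[d(Z_{-j},Z_n)\mid\F_0]=\beta_j-(a_n-a_{n-1})+\psi_{j,n}-\psi_{j+1,n-1}\circ\tau.
\]
Average this over $1\le j,n\le N$. The averages of $\beta_j$ and of $\psi_{j,n}$ are uniformly integrable, so along a subsequence they converge weakly in $L^1$ to functions $\beta$ and $\psi$. Shifting the indices by a bounded amount does not change these limits. Thus $\beta$ is $\F_1$--measurable with $|\beta|\le|g_1|$, the function $\psi$ is $\F_0$--measurable with $0\le\psi\le2\E[\Delta\mid\F_0]$, and
\[
\xi=\beta-\lambda+\psi-\psi\circ\tau\quad\text{satisfies}\quad\E[\xi\mid\F_0]=0.
\]
For fixed $n$ we have $\sum_{k<n}\beta_{j+k}\circ\tau^k=|Z_n|-2(Z_{-j},Z_n)_{id}$, where $k$ starts at $0$. Averaging over $j$ shows that $\sum_{k<n}\beta\circ\tau^k$ lies in $[|Z_n|-2\Delta,|Z_n|]$. Hence
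\begin{equation}\label{eq:approx}
\E\Big||Z_n|-\lambda n-\sum_{k<n}\xi\circ\tau^k\Big|\le6\E\Delta\quad\text{for all }n.
\end{equation}

Next we show that $\xi\in L^2$. For $u>0$, let $h(x)$ be $x^2$ if $|x|\le u$ and $2u|x|-u^2$ otherwise. This function is convex, $h'$ is bounded, and $h(x+y)\le h(x)+2|xy|+y^2$. Since $\psi-\xi=\psi\circ\tau-(\beta-\lambda)$ and $\E[h'(\psi)\xi]=0$,
\begin{align*}
\E[h(\psi-\xi)-h(\psi)+h'(\psi)\xi]&\le2\E[|\beta-\lambda|\,\psi\circ\tau]+\E(\beta-\lambda)^2\\
&\le4\E[(|g_0|+\lambda)\Delta]+\E(|g_1|+\lambda)^2.
\end{align*}
The right side is finite by Proposition \ref{prop:dev}. The integrand on the left is non-negative and tends to $\xi^2$ as $u\to\infty$. By Fatou's lemma, $\sigma^2:=\E\xi^2<\infty$.

The variables $\xi\circ\tau^k$ are stationary, ergodic, square integrable martingale differences. So $n^{-1/2}\sum_{k<n}\xi\circ\tau^k\to\mathcal N(0,\sigma^2)$ by \cite{Bil}, and by \eqref{eq:approx} the same holds for $(|Z_n|-\lambda n)/\sqrt n$.

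It remains to see that $\sigma>0$. As in \cite{MS}, we use idle time. Choose $k$ with $\mu^{*k}(id)>0$, and let $n'=n+\lfloor\epsilon\sqrt n\rfloor$. For small $\epsilon>0$, \eqref{eq:tv} gives $\|\mu^{*kn'}-\mu^{*kn}\|_1\le1$ for all $n$. If $\sigma=0$, then by \eqref{eq:approx} the lengths $|Z_{kn}|$ and $|Z_{kn'}|$ are within $O(1)$ of $\lambda kn$ and $\lambda kn'$ in probability. Since $\lambda>0$, this forces $\|\mu^{*kn'}-\mu^{*kn}\|_1\to2$, a contradiction.
\end{proof}

\appendix

\section{Superlinear-divergent geodesics}\label{app:super}

We recall the definition from \cite{GS,CCHR}, without imposing any growth condition on $f$. A quasi-geodesic $\gamma:\Z\to G$ is \emph{$(f,\theta)$--divergent} if there is a coarsely Lipschitz map $\pi:G\to\gamma$, moving points of $\gamma$ a bounded distance, with the following property. A path outside the $R$--neighbourhood of $\gamma$ has length at least $f(R)$ whenever the $\pi$--images of its endpoints are more than $\theta$ apart. The argument below is essentially \cite[Lemma 3.6]{GS}; compare \cite[Appendix B]{CCHR}.

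\begin{proof}[Proof of Proposition \ref{prop:super}]
We may assume that $\gamma(0)=id$. Write $\pi(x)=\gamma(h(x))$. Then $h$ changes by a bounded amount along each edge, and $d(x,\pi(x))\le C(d(x,\gamma)+1)$ for some $C$. So for small $c>0$ and large $r$, the conditions $|x|\ge r$ and $|h(x)|\le cr$ imply $d(x,\gamma)>2cr$. Decreasing $c$, we find $a,b$ near $\gamma$ with $|a|=|b|=2r$, $h(a)<-cr$ and $h(b)>cr$. A path from $a$ to $b$ avoiding $B(r)$ has a subpath on which $|h|\le cr$ and along which $h$ increases by at least $cr$. This subpath splits into at least $c'r$ pieces whose endpoints have $\pi$--images more than $\theta$ apart. Each piece has length at least $f(cr)$.
\end{proof}

\section{A group without a central limit theorem}\label{app:sharp}

We construct a group $G$ mapping onto $\bar G=F_2\times\Z$ such that, at a sparse sequence of times, the walk on $G$ is no farther from the identity than its image in $\bar G$. To arrange this, we set each typical position of the walk equal to a code word. The code words are short for the generating set of the walk, but long for the alphabet in which we do small cancellation. Encoding elements by small cancellation words comes from Olshanskii's work on distortion \cite{Ols2}. Relations imposed on typical elements are used for a different purpose in \cite{GGO}.

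\subsection{Small cancellation}
Let $H$ be a group whose Cayley graph over a finite alphabet $\cA$ has $\delta$--slim triangles, $\delta\ge1$. Let $\cR$ be a finite set of words closed under inversion and cyclic shifts. A prefix $U$ of $R\in\cR$ is an \emph{$\epsilon$--piece} if there are a prefix $U'$ of some $R'\in\cR$ and words $Y,Y'$ of length at most $\epsilon$ such that $U'=YUY'$ and $YRY^{-1}\ne R'$ in $H$. The set $\cR$ satisfies $C(\epsilon,\zeta,\rho)$ if every $R\in\cR$ is geodesic in $H$, has length at least $\rho$, and has only $\epsilon$--pieces shorter than $\zeta|R|$.

A van Kampen diagram over $H_1=H/\langle\!\langle\cR\rangle\!\rangle$ has $\cR$--cells and cells for the relations of $H$. It is \emph{minimal} if it has the fewest $\cR$--cells for its boundary label. As in \cite[Section 4.1]{OOS}, diagrams are taken up to elementary transformations. A \emph{contiguity subdiagram} of an $\cR$--cell $\Pi$ to a boundary section $q$ is a subdiagram without $\cR$--cells bounded by an arc of $\partial\Pi$, a subpath of $q$, and two paths of length at most $\epsilon$. Its \emph{degree} is the length of that arc divided by $|\partial\Pi|$. We use the following result of Olshanskii \cite{Ols1}, in the form given in \cite[Lemma 4.6]{OOS}, with $\zeta=10^{-3}$.

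\begin{lem}\label{lem:green}
Let $\epsilon\ge2\delta$, let $\rho$ be sufficiently large in terms of $\epsilon$, and let $\cR$ satisfy $C(\epsilon,\zeta,\rho)$.
\begin{enumerate}
\item $H_1$ is hyperbolic with constant at most $4\max_{R\in\cR}|R|$.
\item Suppose that a minimal diagram has an $\cR$--cell, and that its boundary consists of at most $12$ sections whose labels are geodesic in $H$. Then some $\cR$--cell has disjoint contiguity subdiagrams to these sections, at most one for each, of total degree greater than $1-23\zeta=0.977$.
\end{enumerate}
\end{lem}

We record two consequences, for $\rho$ large. If a section is geodesic in $H_1$, then a contiguity arc to it of length $k$ satisfies $k-2\epsilon\le|\partial\Pi|-k+2\epsilon$. So its degree is at most $0.51$. Also, applying (2) with one section shows that non-trivial elements of $\ker(H\to H_1)$ have length at least $\rho/2$.

We say that a path has an \emph{$E$--overlap of length $k$} with a second path if it has two vertices at distance $k$ that both lie within $E$ of the second path. An overlap of words means an overlap of some paths labelled by them.

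\subsection{The walk and the code words}
Let $F$ be the free group on $\cA=\{a,b,t,c_0,c_1,c_2\}$. Let $g\mapsto\bar g$ be the map to $\bar G=F(a,b)\times\langle t\rangle$ that kills $c_0,c_1,c_2$. In quotients of $F$, the symbols $d$ and $|\cdot|$ refer to the alphabet $\cA$; in $\bar G$ they refer to $S_0=\{a,b,t\}^{\pm1}$. Put $\ell=10^{10}$ and
\[
S=\cA^{\pm1}\cup\{(sv)^{\pm1}:\ s\in S_0,\ v\text{ a positive word of length $\ell$ in }c_0,c_1,c_2\}.
\]
Let $\nu$ be the probability measure on $S$ proportional to the weights $N$ on $S_0$ and $1$ elsewhere, where $N$ is a large power of $2$. The image of $\nu$ in $\bar G$ gives the same mass $p<1/6$ to each element of $S_0$, and the rest to the identity. Choose $N$ so that $p>1/7$ and $\sum_s|s|\nu(s)<3/2$. From now on $(Z_n)$ is the $\nu$--walk.

The $F(a,b)$--coordinate of $\bar Z_n$ visits the identity finitely often. Away from the identity, its length increases with probability $3p$ and decreases with probability $p$. These changes are uncorrelated with the steps of the $\langle t\rangle$--coordinate. The classical CLT in $\Z^2$ therefore gives
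\begin{equation}\label{eq:limit}
\frac{|\bar Z_n|-2pn}{\sqrt n}\to\sigma_1\mathcal N_1+\sigma_2|\mathcal N_2|,
\end{equation}
with $\sigma_1,\sigma_2>0$ and independent standard Gaussians $\mathcal N_1,\mathcal N_2$. This limit has non-zero third cumulant, so it is not Gaussian.

A \emph{code word of type $j\ge1$} is a word $s_1v_1\cdots s_mv_m$, with $s_k\in S_0$ and $v_k$ positive words of length $\ell$ in $c_0,c_1,c_2$, such that the string $v_1\cdots v_m$ has $c_2$ exactly in the positions divisible by $j+1$. It is a product of $m$ elements of $S$. Let $\cL_i$ consist of the powers of $a$ and of all subwords of code words of type greater than $i$ and of their inverses. Note two facts. A code word and the inverse of a code word have no common subword of length $2$. The common subwords of a code word of type $i$ and a word in $\cL_i$ have length $O(i)$.

We will construct hyperbolic groups $G_0=F$ and $G_i=G_{i-1}/\langle\!\langle\cR_i\rangle\!\rangle$, all mapping onto $\bar G$, together with numbers $\epsilon_i,\rho_i$ and $n_i\ge i$, such that the following hold for a constant $C_*$ independent of $i$.
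\begin{enumerate}[label=(P\arabic*)]
\item $\cR_i$ satisfies $C(\epsilon_i,\zeta,\rho_i)$ over $G_{i-1}$, and Lemma \ref{lem:green} applies. Its words have length at most $2\rho_i$. Moreover $\epsilon_i\le\log\rho_i$ and $\rho_i\ge2\rho_{i-1}$, where $\rho_0=10\ell$.
\item In $G_{i-1}$, every $\epsilon_i$--overlap of a word in $\cR_i$ with a word in $\cL_i$ is shorter than $\zeta\rho_i$.
\item In $G_{i-1}$, every $10\epsilon_i$--overlap of a word in $\cR_i$ with a power of $a$ has length at most $C_*\log\rho_i$.
\item With probability at least $1-1/i$, the element $Z_{n_i}$ is equal in $G_i$ to a product of $|\bar Z_{n_i}|$ elements of $S$.
\end{enumerate}
In each $G_i$ the line $\gamma=(a^k)_{k\in\Z}$ is a geodesic, because of the map to $\bar G$.

\begin{lem}\label{lem:lift}
Suppose that $G_0,\dots,G_i$ have been constructed. Then the words in $\cL_i$ are geodesic in $G_i$. If two paths in $G_i$ with labels in $\cL_i$ have an $E$--overlap of length $k$, and $k$ is large in terms of $E$ and $G_0,\dots,G_i$, then they share a subpath of length at least $k-2E$. This subpath is traversed by the two paths in the same relative direction as the overlap.
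\end{lem}

\begin{proof}
We prove the first claim by induction. Words in $\cL_0$ are reduced. Let $U\in\cL_i\subset\cL_{i-1}$, and let $U'$ be a geodesic word equal to $U$ in $G_i$. In a minimal diagram for this equality, an $\cR_i$--cell has total contiguity degree at most $\zeta+0.51$, by (P2). So by Lemma \ref{lem:green} the diagram has no $\cR_i$--cells. Thus $U=U'$ in $G_{i-1}$, and $|U|\le|U'|$.

An overlap gives an equality $U'=YUY'$ in $G_i$, where $U,U'\in\cL_i$, $|U|=k$, and $Y,Y'$ are geodesic words of length at most $E$. Suppose that it holds in $G_j$ but not in $G_{j-1}$, for some $1\le j\le i$. As $2\zeta+0.51<0.977$, the cell given by Lemma \ref{lem:green} is contiguous to both $Y$ and $Y'$. Then $k\le2E+2\epsilon_j+2\rho_j$. So for large $k$ the equality holds in $F$, where the conclusion is clear.
\end{proof}

\begin{lem}\label{lem:typical}
There is a constant $C_4$ such that the following holds for every hyperbolic group $H$ through which $F\to\bar G$ factors, and for every $E$. With probability tending to $1$, no geodesic $[id,Z_n]$ in $H$ has an $E$--overlap longer than $C_4\log n$ with a translate of $\gamma$.
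\end{lem}

\begin{proof}
Let $\varphi:H\to F(a,b)$ be the projection. The walk $\varphi(Z_m)$ is symmetric, with spectral radius $q<1$ independent of $H$. So $\Prob(\varphi(Z_m)=g)\le q^m$, and this probability vanishes for $m<|g|$. A union bound gives $c,C>0$ such that, with probability tending to $1$,
\[
d(Z_j,Z_k)\ge c|j-k|-C\log n\quad\text{for all }0\le j,k\le n.
\]

Interpolate the sample path by geodesics, and let $D$ be the largest distance to it from a point $x$ of $[id,Z_n]$. Take the points of $[id,Z_n]$ at distance $2D$ on either side of $x$, or the endpoints if these are closer. They are joined, via the sample path, by a path of length $O(D+\log n)$ avoiding $B(x,D)$. By \cite[Proposition III.H.1.6]{BH}, $D=O(\log(D+\log n))$. Hence $D=O(\log\log n)$.

An $E$--overlap of length $k$ now gives times $j<j'$ with $\varphi(Z_j^{-1}Z_{j'})\in Ba^{k'}B$. Here $|k'|\ge k-2E$, and $B$ is a ball in $F(a,b)$ of radius $O(\log\log n)$. The probability that this occurs for some $k>C_4\log n$ is at most $n^2(\log n)^{O(1)}q^{C_4\log n}$. Take $C_4=3/\log(1/q)$.
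\end{proof}

\subsection{The inductive step}
Let $H=G_{i-1}$ be $\delta$--hyperbolic and put $\epsilon=\epsilon_i=2\delta$. We will take $n=n_i$ large. In this subsection, $O(1)$ denotes quantities independent of $n$.

We use the standard description of axes in $H$, in which $A$ is an absolute constant. Suppose that $g\in H$ has $|g|-2(g^{-1},g)_{id}$ sufficiently large, and let $R$ be a shortest word representing a conjugate of $g$. Then all cyclic shifts of $R$ are geodesic, and
\[
|g|-2(g^{-1},g)_{id}-A\delta\le|R|\le|g|.
\]
There is a $g$--invariant line labelled by $R^\infty$, and each of its subpaths of length at most $|R|$ lies in the $A\delta$--neighbourhood of $[g^k,g^{k+2}]$ for some $k$.

Fix a geodesic word for each $w\in H$. Let $W$ be the set of those $w$ such that $|w|\le2n$, $1.9pn\le|\bar w|\le2.1pn$, and the chosen word has no $(A+20)\epsilon$--overlap longer than $C_4\log n$ with a power of $a$. By the law of large numbers and Lemma \ref{lem:typical}, $\Prob(Z_n\in W)\to1$. Also $\#W\le12^{2n+1}$.

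For each $w\in W$, take a geodesic word $s_1\cdots s_m$ for $\bar w$ and complete it to a code word $u_w=s_1v_1\cdots s_mv_m$ of type $i$. We can arrange that
\begin{equation}\label{eq:unique}
\text{no word of length $300n$ occurs twice among the subwords of the $u_w$, $w\in W$.}
\end{equation}
To see this, fill the free positions independently and uniformly with $c_0$ or $c_1$. A subword of length $300n$ has at least $50n$ free positions. Revealing the letters in order shows that two distinct occurrences agree with probability at most $2^{-50n}$. There are only $O(2^{15n})$ pairs of occurrences.

Let $g_w=u_ww^{-1}\in H$, which maps to the identity of $\bar G$. Let $R_w$ be a shortest word representing a conjugate of $g_w$. Let $\cR_i$ consist of the cyclic shifts of the words $R_w^{\pm1}$, and let $\rho_i$ be their least length. Since $u_w=w$ in $G_i$, property (P4) holds for large $n$.

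\medskip
\emph{Lengths.} Apart from its last $2n+O(1)$ steps, $[id,g_w]$ stays $O(1)$--close to a path labelled by $u_w$. Apart from its first $2n+O(1)$ steps, $[id,g_w^{-1}]$ stays $O(1)$--close to a path labelled by $u_w^{-1}$. The words $u_w$ and $u_w^{-1}$ lie in $\cL_{i-1}$ and have no common subword of length $2$. So Lemma \ref{lem:lift} gives $(g_w^{-1},g_w)_{id}\le2n+O(1)$. Thus $|u_w|-7n\le|R_w|\le|u_w|+2n$. It follows that $\rho_i\ge2\cdot10^9n$ and that all words of $\cR_i$ have length at most $2\rho_i$.

The $g_w$--invariant broken line through $id$ labelled by $(u_ww^{-1})^\infty$ consists of alternating geodesic \emph{$u$--sides} and \emph{$w$--sides}. Every subpath of length at most $|R_w|$ of the associated line $R_w^\infty$ lies in the $(A+2)\delta$--neighbourhood of four consecutive sides.

\medskip
\emph{Overlaps.} Suppose that a word of $\cR_i$ has a $10\epsilon$--overlap of length $k$ with $U\in\cL_i$. All vertices between the two overlap points are within $11\epsilon+1$ of the path labelled by $U$. Assign to each of them a nearby side, among the four. By the pigeonhole principle, one side has an $(A+20)\epsilon$--overlap with $U$ of length at least $k/4-O(1)$.

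For a $u$--side, this length is $O(1)$ by Lemma \ref{lem:lift}, because $u_w$ has type $i$. For a $w$--side it is at most $2n$, and at most $C_4\log n$ when $U$ is a power of $a$. This proves (P2), and (P3) with $C_*=5C_4$.

\medskip
\emph{Pieces.} Suppose that $U'=YUY'$ as in the definition of an $\epsilon$--piece, with $|U|\ge\zeta\rho_i$. The line $R'^\infty$ through $id$ and the line $R^\infty$ through $Y$ then fellow travel, in the same direction, along $U$. Write $YRY^{-1}=hg_w^{\pm1}h^{-1}$ and $R'=h'g_{w'}^{\pm1}h'^{-1}$, where $h$ and $h'$ carry the lines associated with $w$ and $w'$ onto these two lines.

Apply the pigeonhole principle to the $16$ pairs of sides. A side of the first translated broken line has an $O(1)$--overlap with a side of the second, of length at least $\zeta\rho_i/16-O(1)>10^4n$. Both must be $u$--sides. By Lemma \ref{lem:lift} they share a subpath of length $300n$, which they traverse in the same direction because they have no cancelling subwords. By \eqref{eq:unique}, $w=w'$ and the two sides coincide. So $h^{-1}h'\in\langle g_w\rangle$, and $R'=(YRY^{-1})^{\pm1}$ in $H$. The sign is positive because the lines travel in the same direction. Thus $U$ is not a piece, and (P1) holds for large $n$. This completes the construction.

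\subsection{Contraction}
Let $G$ be the direct limit of the groups $G_i$.

\begin{lem}\label{lem:contract}
There is a constant $C$ with the following property. If $x,y\in G$ satisfy $d(x,y)\le d(x,\gamma)/2$, and $x_0,y_0$ are closest points to them on $\gamma$, then $d(x_0,y_0)\le C\log(2+d(x,\gamma))$.
\end{lem}

\begin{proof}
We first prove that in $G_i$, for $i\ge1$, the same hypothesis gives $d(x_0,y_0)\le C'\log\rho_i$ with $C'$ independent of $i$. Write $H,\delta,\epsilon,\rho$ for $G_{i-1}$, its hyperbolicity constant, $\epsilon_i$ and $\rho_i$.

\textbf{Case 1.} Suppose that $d(x,y)\le\rho/10$. Consider quadrilaterals of the following kind. The bottom is $[x_0,y_0]\subset\gamma$. The lateral sides are initial segments $[x_0,x']$ and $[y_0,y']$ of fixed geodesics $[x_0,x]$ and $[y_0,y]$ in $G_i$. The top has length at most $\rho/10$ and its label is geodesic in $H$. We start with the one whose top is $[x,y]$.

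Suppose that a minimal diagram for such a quadrilateral has an $\cR_i$--cell, and let $\Pi$ be the cell given by Lemma \ref{lem:green}. Its contiguity degree is at most $\zeta$ to the bottom, $0.11$ to the top, and $0.51$ to each lateral side. So $\Pi$ is contiguous to both lateral sides. Together with these two contiguity subdiagrams, it separates the top from the bottom. The part of the diagram below them is bounded above by an arc of $\partial\Pi$ and two paths of length at most $\epsilon$. This arc shares no edge with the contiguity arcs to the top and the lateral sides, so its length is at most $24\zeta\cdot2\rho$. Replacing this upper boundary by a geodesic of $H$ gives a quadrilateral of the same kind, whose minimal diagram has fewer $\cR_i$--cells.

Repeating this, we reach a quadrilateral that closes up in $H$. In $H$, the points $x_0,y_0$ are still closest to $x',y'$ on $\gamma$, since $G_i$ is a quotient of $H$. By hyperbolicity, either $d(x_0,y_0)<10\delta$ or the top passes within $7\delta$ of both $x_0$ and $y_0$. Assume the latter. If the top is the original $[x,y]$, then $d(x,\gamma)\le d(x,y)+7\delta$, so $d(x,\gamma)\le14\delta$ and $d(x_0,y_0)\le42\delta$. Otherwise the endpoints of the top are within $\epsilon$ of the endpoints of a subword of a relator. That subword passes within $10\epsilon$ of $x_0$ and $y_0$, and (P3) gives $d(x_0,y_0)\le C_*\log\rho+20\epsilon$. As $\delta\le\epsilon\le\log\rho$, this settles Case 1.

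\textbf{Case 2.} In general, $G_i$ is $\delta'$--hyperbolic with $\delta'=8\rho$. Suppose that $d(x,\gamma)>1000\delta'$. Then the point of $[x_0,x]$ at distance $100\delta'$ from $x_0$ is within $2\delta'$ of a point of $[y_0,y]$, and we replace $x,y$ by these two points. So we may assume that $d(x,\gamma)\le1000\delta'$. We may also assume that $d(x,\gamma)\ge4$, as the claim is otherwise trivial. Cut $[x,y]$ into an absolutely bounded number of pieces of length at most $\min(\rho/10,d(x,\gamma)/4)$, and apply Case 1 to each.

Now let $x,y\in G$ and $D=d(x,\gamma)\ge1$. Translate so that $x_0=id$. Let $i\ge0$ be least with $\rho_{i+1}\ge1000D$. Non-trivial elements of $\ker(G_i\to G)$ have length at least $500D$, so the configuration lifts isometrically to $G_i$. If $i=0$, then $x_0=y_0$. Otherwise $\rho_i<1000D$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
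Let $P$ be the elementary abelian $2$--group of order $N$. Let $\Gamma=G\times P$, with the generating set
\[
\tilde S=(S_0\times P)\cup(S\times\{0\}).
\]
Since $\rho_1>10\ell$, the set $S$ embeds in $G$. So the simple random walk on $\Gamma$ projects to the $\nu$--walk on $G$. The $\tilde S$--length of an element of $\Gamma$ differs by at most $2$ from the $S$--length of its projection.

(1) The group $\Gamma$ maps onto $\bar G$, and hence onto $F_2$. A subset of a geodesic space is Morse if balls of radius half their centre's distance to it have closest point projections of sublinear diameter \cite[Theorem 1.4]{ACGH}. So $\gamma$ is Morse in $G$ by Lemma \ref{lem:contract}, and $(a,0)$ is a Morse element of $\Gamma$.

(2) The elements $(a,0)^{\pm2r}$ have $\tilde S$--length $2r$. Let $r$ be large, and take a path between them that avoids the $\tilde S$--ball of radius $r$. It projects to a path $\omega$ in the Cayley graph of $(G,\cA)$ that is at most $\ell+1$ times as long and avoids $B(r/2)$. We may assume that $\omega$ has length at most $r^2$. Its closest point projection to $\gamma$ has to cross $I=\{a^k:|k|\le r/4\}$, and vertices of $\omega$ projecting into $I$ are at least $r/4$ from $\gamma$. By Lemma \ref{lem:contract}, the projection moves by $O(\log r)$ along each edge of $\omega$. It also moves by $O(\log r)$ along each subpath of length $\lfloor r/8\rfloor$ that starts at a vertex projecting into $I$. So $\omega$ contains at least a constant times $r/\log r$ consecutive such subpaths, which proves (2).

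(3) Every element of $S$ maps to an element of $\bar G$ of length at most $1$, so the $S$--length of $Z_n$ in $G$ is at least $|\bar Z_n|$. By (P4), equality holds at time $n_i$ with probability tending to $1$. So along the sequence $(n_i)$, the word length of the simple random walk on $\Gamma$ has the limit law \eqref{eq:limit}. This law is non-degenerate and not Gaussian. By the convergence of types theorem, no other centering and scaling can produce the limit $\mathcal N(0,1)$.
\end{proof}

\end{document}
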